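\documentclass[10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\db}{\bar\partial}
\newcommand{\tv}{\mathsf{t}}
\newcommand{\wto}{\rightharpoonup}
\newcommand{\jb}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Av}{Av}

\title{ABSOLUTE CONTINUITY AND FLAT BANDS \\ IN PLANAR MAGNETO-OPTIC MEDIA}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent A flat band of a periodic wave operator is a dispersion relation which does not depend on quasimomentum. It is the only obstruction to absolute continuity of the spectrum. We study the absolute continuity problem for 2D periodic operators $\rho^{-1}(-\nabla\cdot A\nabla+V)$ whose leading coefficient $A$ is Hermitian rather than real, as in the magneto-optic crystals of topological photonics. We prove that the spectrum is purely absolutely continuous (1) whenever $A$ is H\"older continuous with exponent greater than $1/2$, and (2) for gyrotropic media with jumps of any size across smooth interfaces, such as arrays of ferrite rods. In both cases, the Floquet-Bloch problem at large complex quasimomentum reduces to a pair of effective Cauchy-Riemann problems. The exponent $1/2$ is critical: we construct a medium, H\"older continuous of every order less than $1/2$ and with arbitrarily weak gyrotropy, which has a flat band.
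\end{abstract}

\section{Introduction}

A {\it flat band} of a periodic medium is an energy at which a Floquet-Bloch state exists for every quasimomentum. Waves at such an energy can be superposed into localized standing waves. Whether a scalar second-order periodic elliptic operator can have a flat band is the {\it absolute continuity problem}; see \cite[Section 6]{Ku16}, and \cite{Ku01} for photonic crystals. Thomas \cite{Th} excluded flat bands for Schr\"odinger operators, and Sobolev \cite{So} did so for smooth magnetic potentials. In dimensions three and higher, Filonov \cite{Fi} constructed a flat band with H\"older continuous leading coefficients. For generic real coefficients there are none \cite{FH}.

We study this problem in the plane, for the operators
\begin{equation}\label{eq:H}
H=\rho^{-1}(-\nabla\cdot A\nabla+V),\qquad A=\Re A+a\,\sigma_2,\qquad \sigma_2=\begin{bmatrix}0&-i\\ i&0\end{bmatrix},
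\end{equation}
where $A(x)$ is Hermitian and positive definite. The real function $a$, the {\it gyrotropy}, models a magneto-optic effect and breaks time-reversal symmetry. Such operators govern the photonic Chern insulators proposed by Haldane and Raghu \cite{HR} and realized with ferrite rods by Wang et al. \cite{Wa}.

For real $A$, the planar problem has been studied extensively, with magnetic and electric potentials of low regularity; see \cite{Mo,BS,SS,Da} and the references therein. These results apply to gyrotropic media through identities such as
\begin{equation}\label{eq:mag}
-\nabla\cdot(I+a\sigma_2)\nabla=\bigl(-i\nabla-\tfrac12\nabla^\perp a\bigr)^2-\tfrac14|\nabla a|^2,\qquad \nabla^\perp=(-\partial_2,\partial_1).
\end{equation}
This requires $\nabla a$ to be at least square integrable. It excludes general H\"older continuous media, and it excludes every crystal made of homogeneous gyrotropic rods in air. In the opposite direction, Filonov's example has no planar analogue with real $A$: its eigenfunction is compactly supported, and real planar equations have the unique continuation property even for measurable coefficients \cite{Al}.

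\subsection{Summary of results}

\begin{itemize}
\item {\it Absolute continuity above half a derivative:} If $A\in C^\alpha$ with $\alpha>1/2$, the spectrum of $H$ is purely absolutely continuous (Theorem \ref{thm:holder}).

\item {\it Absolute continuity for sharp interfaces:} The same holds for $A=\gamma I+a\sigma_2$ when $\gamma$ and $a$ jump across smooth curves (Theorem \ref{thm:jump}). No condition is imposed on the contrast, the symmetry or the curvature.

\item {\it A flat band below half a derivative:} There is a medium with $A=I+a\sigma_2$, where $a$ is arbitrarily small and lies in $C^\alpha$ for all $\alpha<1/2$, which has a flat band (Theorem \ref{thm:flat}). Thus $1/2$ is the critical H\"older exponent for the absolute continuity problem in the class \eqref{eq:H}. We do not decide the case $\alpha=1/2$.
\end{itemize}

\noindent The first two results use Thomas' method of complex quasimomenta. The use of $\partial u$ and $\db u$ as unknowns is familiar from the planar inverse conductivity problem \cite{BU}. For Theorem \ref{thm:holder}, we take from Haberman and Tataru \cite{HT} both the norm weighted by the square root of the symbol and the idea of averaging over the large parameter.

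The third result follows the scheme of Pli\'s \cite{Pl} and Miller \cite{Mi}, in which a solution is passed to ever higher frequencies, arranged around a closed surface as in \cite{Fi}. For planar first-order systems, see Rosay \cite{Ro}. Our contribution is an exact transition between frequencies in a lossless medium at nonzero energy. The exponent $1/2$ also occurs in recent work on unique continuation for real scalar conductivities \cite{HC}; see also \cite{Je}.

\subsection{Outline of article}

Section \ref{sec:model} states the theorems, and Section \ref{sec:fb} reviews Floquet-Bloch theory and changes of variables. Sections \ref{sec:holder}, \ref{sec:jump} and \ref{sec:flat} prove Theorems \ref{thm:holder}, \ref{thm:jump} and \ref{thm:flat}, respectively. Section \ref{sec:open} discusses what remains open. Two longer calculations are placed in Appendices \ref{apx:red} and \ref{apx:cell}.

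\subsection{Notation and conventions}

\begin{itemize}
\item We identify $x\in\R^2$ with $z=x_1+ix_2$, and write $\partial=\frac12(\partial_1-i\partial_2)$, $\db=\frac12(\partial_1+i\partial_2)$. For $\xi,z\in\C$, we set $\xi\cdot z=\Re(\bar\xi z)$ and $\jb{\xi}=(1+|\xi|^2)^{1/2}$.
\item $\Lambda$ is a lattice, $\T=\R^2/\Lambda$, and $\Lambda^*=\{\eta:\eta\cdot\Lambda\subset2\pi\Z\}$. The measure on $\T$ is normalized so that the functions $e_\eta=e^{i\eta\cdot z}$, $\eta\in\Lambda^*$, are orthonormal.
\item Unlabeled norms are $L^2(\T)$ norms or the corresponding operator norms. Weak convergence is denoted by $\wto$. For an operator $X$ on $\T$ and $\xi\in\Lambda^*$, we write $X^\xi=e_{-\xi}Xe_\xi$.
\end{itemize}

\section{Overview of the model and results}\label{sec:model}

\begin{definition}
{\rm (Periodic media.)} A periodic medium is a triple $(A,V,\rho)$ of bounded, measurable, $\Lambda$-periodic functions, where $V$ and $\rho$ are real, $A$ is a Hermitian $2\times2$ matrix, and $A\geq cI$, $\rho\geq c$ for some $c>0$. Its Hamiltonian $H$ is the self-adjoint operator on $L^2(\R^2;\rho\,dx)$ defined by the form $\int(\overline{\nabla u}\cdot A\nabla u+V|u|^2)\,dx$ on $H^1(\R^2)$.
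\end{definition}

\subsection{Media without flat bands}

\begin{theorem}\label{thm:holder}
{\rm (H\"older continuous media.)} If $A\in C^\alpha(\T)$ for some $\alpha>1/2$, then the spectrum of $H$ is purely absolutely continuous.
\end{theorem}

\begin{theorem}\label{thm:jump}
{\rm (Media with sharp interfaces.)} Let $\Sigma\subset\T$ be a finite union of disjoint, smooth, simple closed curves. If $A=\gamma I+a\sigma_2$ with real $\gamma,a\in W^{1,\infty}(\T\setminus\Sigma)$, then the spectrum of $H$ is purely absolutely continuous.
\end{theorem}

\noindent Theorem \ref{thm:jump} covers in-plane propagation, in either polarization, through a periodic array of disjoint, smooth, lossless and non-dispersive rods magnetized along their axes.

\subsection{A medium with a flat band}

Define the concave, nondecreasing modulus of continuity
\begin{equation}\label{eq:omega}
\omega(r)=r^{1/2}\log(e^2/r)\quad(0<r\leq1),\qquad \omega(r)=2\quad(r\geq1).
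\end{equation}

\begin{theorem}\label{thm:flat}
{\rm (Flat bands.)} Fix a lattice $\Lambda$, an energy $E>0$, and $\varepsilon>0$. There are real $\Lambda$-periodic functions $a$ and $\rho>0$, both in $C^\alpha$ for every $\alpha<1/2$, with
\[
|a(x)|\leq\varepsilon,\qquad |a(x)-a(x')|\leq\varepsilon\,\omega(|x-x'|),
\]
such that $-\nabla\cdot(I+a\sigma_2)\nabla u=E\rho u$ has a nonzero, compactly supported weak solution $u\in C^1(\R^2)$. In particular, $E$ is an eigenvalue of infinite multiplicity for the medium $(I+a\sigma_2,0,\rho)$.
\end{theorem}

\noindent Taking $V=E(1-\rho)$, we see that $E$ is also an eigenvalue of $-\Delta+V-\nabla\cdot a\sigma_2\nabla$.

\begin{remark}\label{rmk:scaling}
{\rm (Scaling.)} The exponent can be anticipated as follows. A gyrotropic grating of amplitude $\delta$ and frequency about $2N$ couples the two circular polarizations of an evanescent wave of frequency $N$. Over a distance $(\delta N)^{-1}$, it can replace one by the other and raise the frequency by $\delta N$. Doubling the frequency therefore takes a distance $(\delta^2N)^{-1}$. For $\delta=N^{-\alpha}$, infinite frequency is reached within a finite distance exactly when $\alpha<1/2$.
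\end{remark}

\section{Floquet-Bloch theory and changes of variables}\label{sec:fb}

\subsection{Complex quasimomenta}

We use the following standard result; see \cite{Th,BS,FS} and \cite[Theorem 6.10]{Ku16}.

\begin{proposition}\label{prop:fb}
{\rm (Thomas' criterion.)} The Hamiltonian of a periodic medium has no singular continuous spectrum. If it has an eigenvalue $E$, then for every ${\bf k}\in\C^2$ there is a nonzero $w\in H^1(\T)$ such that $u=e^{i{\bf k}\cdot x}w$ is a weak solution of $-\nabla\cdot A\nabla u+(V-E\rho)u=0$.
\end{proposition}

\noindent No smoothness is needed here. The fiber operators $H^1(\T)\to H^{-1}(\T)$ are Fredholm of index zero and polynomial in ${\bf k}$. If they fail to be invertible on a real set of positive measure, they fail to be invertible everywhere.

\subsection{Isothermal coordinates}

An orientation-preserving $C^1$ diffeomorphism $f$ transforms $A$, $V$, $\rho$ into
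\[
f_*A=\frac{Df\,A\,Df^{\mathsf T}}{\det Df}\circ f^{-1},\qquad \frac{V}{\det Df}\circ f^{-1},\qquad \frac{\rho}{\det Df}\circ f^{-1},
\]
and $u\mapsto u\circ f^{-1}$ is a unitary equivalence. We have $M\sigma_2M^{\mathsf T}=(\det M)\sigma_2$ for every $2\times2$ matrix $M$, an identity used for linear deformations in \cite{CMW}. Hence $f_*(a\sigma_2)=(a\circ f^{-1})\sigma_2$. The real part of $A$ is normalized by the following classical result.

\begin{proposition}\label{prop:iso}
{\rm (Isothermal coordinates.)} Let $0<\alpha<1$, and let $S\in C^\alpha$ be real, symmetric and positive definite, with $\det S=1$. In each of the following cases there is an orientation-preserving $C^{1,\alpha}$ diffeomorphism $f$ of $\R^2$ with $f_*S=I$.
\begin{enumerate}
\item If $S$ is $\Lambda$-periodic, we may take $f(x+v)=f(x)+Mv$ for $v\in\Lambda$, with $M$ invertible.
\item If $S-I$ is supported in a fixed disc, we may take $f$ to be the principal solution of the associated Beltrami equation. Then $\|Df-I\|_\infty\leq C\|S-I\|_{C^\alpha}$ when the right-hand side is small.
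\end{enumerate}
\end{proposition}

\noindent See \cite{SS} for the periodic map, and \cite[Chapters 5 and 15]{AIM} for principal solutions and regularity. The last bound follows from the Neumann series for the principal solution, since the Beurling transform is bounded on H\"older functions supported in a fixed disc.

\subsection{The equation on the torus}

For Theorem \ref{thm:holder}, we may assume $\alpha<1$ and apply Proposition \ref{prop:iso} to $S=\Re A/\sqrt{\det\Re A}$. Thus, after a change of lattice, $A=\gamma I+a\sigma_2$ in both Theorems \ref{thm:holder} and \ref{thm:jump}. Set
\[
\gamma_\pm=\gamma\pm a\geq c>0,\qquad \Gamma=\gamma_++\gamma_-.
\]
Since $\nabla u=\partial u\,(1,i)+\db u\,(1,-i)$ and $\sigma_2(1,\pm i)=\pm(1,\pm i)$, we have
\[
\nabla\cdot A\nabla u=2\db(\gamma_+\partial u)+2\partial(\gamma_-\db u).
\]
For $k_1,k_2\in\C\setminus\Lambda^*$, introduce the invertible Fourier multipliers
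\[
D_1=-2i\db+k_1,\qquad D_2=-2i\partial+\overline{k_2},
\]
with symbols $\eta+k_1$ and $\overline{\eta+k_2}$. For $\xi\in\Lambda^*$, choose ${\bf k}\in\C^2$ so that $2{\bf k}\cdot x=\overline{(k_2+\xi)}\,z+k_1\bar z$. After absorbing $-E\rho$ into $V$, the equation of Proposition \ref{prop:fb} becomes
\begin{equation}\label{eq:main}
D_1\gamma_+D_2^\xi w+D_2^\xi\gamma_-D_1w+2Vw=0,\qquad w\in H^1(\T).
\end{equation}
To prove Theorems \ref{thm:holder} and \ref{thm:jump}, it suffices to find, for each bounded $V$, one triple $(k_1,k_2,\xi)$ for which \eqref{eq:main} has only the zero solution. We fix $k_1,k_2$ and let $|\xi|\to\infty$. Constants may depend on $k_1,k_2$, but not on $\xi$.

\section{Absolute continuity for H\"older continuous media}\label{sec:holder}

Fix $\beta$ with $1/2<\beta<\alpha$. By the Gagliardo formula for the $H^{1/2}$ norm and duality,
\begin{equation}\label{eq:mult}
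\|bf\|_{H^{\pm1/2}}\leq C\|b\|_{C^\beta}\|f\|_{H^{\pm1/2}}.
\end{equation}
Note also that the Fej\'er means of $\gamma_\pm$ converge to $\gamma_\pm$ in $C^\beta$.

\subsection{Effective operators}

Introduce the Fourier multipliers
\[
U_j=D_j|D_j|^{-1},\qquad Z=|D_1|^{1/2}|D_2^\xi|^{1/2},\qquad W=|D_1|^{-1/2}|D_2^\xi|^{1/2}.
\]
The $U_j$ are unitary. For $|\xi|$ large, one of $|\eta+k_1|$, $|\eta+\xi+k_2|$ exceeds $|\xi|/4$, and both are bounded below. Hence $\|Z^{-1}\|^2\leq C/|\xi|$. In terms of $\phi=Zw\in L^2(\T)$, equation \eqref{eq:main} reads
\begin{equation}\label{eq:T}
T_\xi\phi=-2Z^{-1}VZ^{-1}\phi,\qquad T_\xi=U_1W^{-1}\gamma_+WU_2^\xi+U_2^\xi W\gamma_-W^{-1}U_1.
\end{equation}
Near the frequencies $\eta=0$ and $\eta=-\xi$, the operator $T_\xi$ is governed by the {\it effective operators}
\[
T_1=|D_1|^{-1/2}(D_1\gamma_++\gamma_-D_1)|D_1|^{-1/2},\qquad
T_2=|D_2|^{-1/2}(\gamma_+D_2+D_2\gamma_-)|D_2|^{-1/2},
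\]
which are bounded by \eqref{eq:mult}. Write $\Av_\tau$ for the average over $\{\xi\in\Lambda^*:\tau\leq|\xi|\leq2\tau\}$.

\begin{proposition}\label{prop:red}
{\rm (Reduction to the effective operators.)} The operators $K_j=T_j-U_j\Gamma$ are compact. With $\vartheta=\bar\xi/|\xi|$,
\begin{equation}\label{eq:red}
T_\xi=U_1U_2^\xi\Gamma+\vartheta K_1-\bar\vartheta K_2^\xi+\mathcal R_\xi,\qquad\text{where}\quad \lim_{\tau\to\infty}\Av_\tau\|\mathcal R_\xi\|=0.
\end{equation}
\end{proposition}

\noindent Proposition \ref{prop:red} is proved in Appendix \ref{apx:red}.

\begin{proposition}\label{prop:inj}
{\rm (Injectivity of the effective operators.)} There are $k_1,k_2\in\C\setminus\Lambda^*$ for which $T_1$ and $T_2$ are injective.
\end{proposition}

\begin{proof}
Since $2\beta>1$, multiplication extends continuously to $C^\beta\times B^{\beta-1}_{\infty,\infty}\to B^{\beta-1}_{\infty,\infty}$; see \cite[Section 2.8]{BCD}. Thus $g=-2i\Gamma^{-1}\db\gamma_+$ is a well-defined element of $B^{\beta-1}_{\infty,\infty}(\T)$. Let $c_1$ be its mean, and let $\theta\in C^\beta(\T)$ be the mean-zero solution of $-2i\db\theta=g-c_1$. Neither depends on $k_1$, and both depend continuously on $\gamma_\pm\in C^\beta$.

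For smooth $\gamma_\pm$, the product rule gives
\[
D_1\gamma_++\gamma_-D_1=\Gamma e^{-\theta}(D_1+c_1)e^{\theta}.
\]
By approximation in $C^\beta$ and \eqref{eq:mult}, this identity of operators $H^{1/2}\to H^{-1/2}$ holds for the given $\gamma_\pm$. Each factor is invertible if $k_1+c_1\notin\Lambda^*$. The argument for $T_2$ is the same, with $\partial\gamma_-$ in place of $\db\gamma_+$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:holder}}

Take $k_1,k_2$ from Proposition \ref{prop:inj}. By Proposition \ref{prop:red}, there are $\xi_n\in\Lambda^*$ with $|\xi_n|\to\infty$ and $\|\mathcal R_{\xi_n}\|\to0$. Suppose that \eqref{eq:main} has a nonzero solution for each $\xi_n$. Then \eqref{eq:T} and \eqref{eq:red} give unit vectors $\phi_n$ with
\begin{equation}\label{eq:seq}
U_1U_2^{\xi_n}\Gamma\phi_n+\vartheta_nK_1\phi_n-\bar\vartheta_ne_{-\xi_n}K_2e_{\xi_n}\phi_n\to0\quad\text{in }L^2(\T).
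\end{equation}
Along a subsequence, $\vartheta_n\to\vartheta$, $\phi_n\wto\phi^{(1)}$, and $e_{\xi_n}\phi_n\wto\phi^{(2)}$.

Since $K_2$ is compact, $K_2e_{\xi_n}\phi_n$ converges in norm, so the third term of \eqref{eq:seq} tends weakly to zero. The symbol of $U_2^{\xi_n}$ tends pointwise to $\vartheta$. Pairing \eqref{eq:seq} with each $e_\eta$ therefore gives $T_1\phi^{(1)}=0$. If we first multiply \eqref{eq:seq} by $e_{\xi_n}$, the same reasoning gives $T_2\phi^{(2)}=0$, because the symbol of $U_1^{-\xi_n}$ tends pointwise to $-\bar\vartheta$.

Hence $\phi^{(1)}=\phi^{(2)}=0$, and the second and third terms of \eqref{eq:seq} tend to zero in norm. It follows that $\|\Gamma\phi_n\|\to0$, which contradicts $\Gamma\geq2c$. \qed

\section{Absolute continuity for media with sharp interfaces}\label{sec:jump}

A function with a jump is not a multiplier on $H^{1/2}$, so the preceding argument does not apply. We work instead with traces on $\Sigma$. The effective operators are replaced by two Riemann-Hilbert problems, and no averaging is needed.

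\subsection{Transmission conditions}

Orient $\Sigma$, and let $\tv\in\C$ be its unit tangent. Denote the traces of $f$ from the left and right by $f^l$ and $f^r$, and set $[f]=f^l-f^r$. If $f\in H^1(\T\setminus\Sigma)$, the singular parts of the distributions $D_1f$ and $D_2f$ are $[f]\tv\,\delta_\Sigma$ and $-[f]\bar\tv\,\delta_\Sigma$, respectively.

Let $w$ solve \eqref{eq:main}. Tangential difference quotients show, as usual for transmission problems, that $w\in H^2(\T\setminus\Sigma)$. Set
\[
P=D_2^\xi w,\qquad R=e_\xi D_1w.
\]
Comparing symbols gives $\|w\|\leq C|\xi|^{-1}(\|P\|+\|R\|)$ for large $|\xi|$. Away from $\Sigma$,
\begin{equation}\label{eq:bulk}
D_1P=h,\qquad D_2R=e_\xi h,\qquad h=2\Gamma^{-1}\bigl(i(\db\gamma_+)P+i(\partial\gamma_-)e_{-\xi}R-Vw\bigr).
\end{equation}
On $\Sigma$, put $Q^{l,r}=e_{-\xi}\bar\tv^2R^{l,r}$. The singular parts of the identity $D_1P=D_2^\xi(e_{-\xi}R)$ and of \eqref{eq:main} give
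\begin{equation}\label{eq:jumps}
[P]+[Q]=0,\qquad [\gamma_+P]=[\gamma_-Q].
\end{equation}
Eliminating $Q^r$ or $Q^l$, we obtain
\begin{equation}\label{eq:elim}
\begin{aligned}
{}[\gamma_-]Q^l&=(\gamma_+^l+\gamma_-^r)P^l-\Gamma^rP^r,\\
[\gamma_-]Q^r&=\Gamma^lP^l-(\gamma_+^r+\gamma_-^l)P^r.
\end{aligned}
\end{equation}
The pair $(\bar R,\bar P)$ satisfies relations of the same form as \eqref{eq:bulk}--\eqref{eq:jumps}, with $\gamma_\pm$ interchanged and $(k_1,k_2)$ replaced by $(-k_2,-k_1)$. We use this symmetry to transfer conclusions from $P$ to $R$.

\subsection{Effective Riemann-Hilbert problems}

Let $\Pi_+$ and $\Pi_-$ be the orthogonal projections of $L^2(\Sigma)$ onto the nonnegative and negative Fourier modes in arclength on each component. Near the origin, the convolution kernel of $D_1^{-1}$ is $i/(2\pi z)$ plus a bounded function. Thus $D_1^{-1}(j\tv\,\delta_\Sigma)$ is the Cauchy integral of $j$, up to an operator with bounded kernel. The Plemelj formulas on smooth curves \cite{GK} give the following facts about
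\begin{equation}\label{eq:rep}
f=D_1^{-1}(h+j\tv\,\delta_\Sigma),\qquad (h,j)\in L^2(\T)\times L^2(\Sigma).
\end{equation}
\begin{enumerate}
\item[(C1)] The restrictions of $f$ to curves parallel to $\Sigma$ converge in $L^2(\Sigma)$ to traces $f^l$, $f^r$. These depend boundedly on $(h,j)$, and $[f]=j$.
\item[(C2)] The maps from $(h,j)$ to $f\in L^2(\T)$, to $\Pi_-f^l$ and to $\Pi_+f^r$ are compact.
\end{enumerate}
We also use the fact that $\Pi_\mp g\Pi_\pm$ is compact for continuous $g$; it has finite rank when $g$ is a trigonometric polynomial.

\begin{proposition}\label{prop:RH}
{\rm (Uniqueness for a positive jump.)} Let $b\in L^\infty(\T)$, and let $G$ be a positive function on $\Sigma$ with $\log G\in L^\infty$. There is $c_1\in\C$ with the following property. Suppose that $k_1,k_1+c_1\notin\Lambda^*$, and that $f$ has the form \eqref{eq:rep} and satisfies
\[
(D_1+b)f=0\quad\text{in }\T\setminus\Sigma,\qquad f^r=Gf^l\quad\text{on }\Sigma.
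\]
Then $f=0$.
\end{proposition}

\begin{proof}
Let $c_1$ be the mean of $b+(\log G)\tv\,\delta_\Sigma$, and solve
\[
-2i\db\theta=b+(\log G)\tv\,\delta_\Sigma-c_1\quad\text{on }\T.
\]
Locally, $\theta$ is the Cauchy integral of $\log G$ plus a continuous function. Hence it has traces as in (C1), with $[\theta]=\log G$. Since $\log G$ is real, the real part of its Cauchy integral is a double layer potential with bounded density. It follows that $\Re\theta$ is bounded.

The restrictions of $e^\theta f$ to parallel curves therefore converge in $L^1(\Sigma)$, and $[e^\theta f]=e^{\theta^r}(Gf^l-f^r)=0$. Away from $\Sigma$, the product rule gives $(D_1+c_1)(e^\theta f)=0$. As there is no jump, this equation holds on $\T$. Since $D_1+c_1$ is invertible, $f=0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:jump}}

Choose a unit vector $\nu$ such that $\{\nu\cdot\tv=0\}\subset\Sigma$ has measure zero; all but countably many directions will do. Define
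\[
b=-2i\Gamma^{-1}\db\gamma_+\ \text{ on }\T\setminus\Sigma,\qquad
G=\begin{cases}(\gamma_+^l+\gamma_-^r)/\Gamma^r,&\nu\cdot\tv>0,\\ \Gamma^l/(\gamma_+^r+\gamma_-^l),&\nu\cdot\tv<0.\end{cases}
\]
Fix $k_1$ as in Proposition \ref{prop:RH}. Fix $-k_2$ in the same way, with $\gamma_\pm$ interchanged. Take $\xi_n\in\Lambda^*$ with $|\xi_n|\to\infty$ and $\xi_n/|\xi_n|\to\nu$. Suppose that \eqref{eq:main} has a nonzero solution $w_n$ for each $\xi_n$, normalized by
\begin{equation}\label{eq:norm}
\|P_n\|+\|R_n\|+\|[P_n]\|_{L^2(\Sigma)}+\|[R_n]\|_{L^2(\Sigma)}=1.
\end{equation}
Then $w_n\to0$ in $L^2(\T)$, and by \eqref{eq:bulk} the functions $P_n$ have the form \eqref{eq:rep} with bounded data. The same is true of $\bar R_n$, with $-k_2$ in place of $k_1$. Pass to a subsequence along which these data converge weakly. By (C1) and (C2), $P_n\to P$ and $R_n\to R$ in $L^2(\T)$, all traces converge weakly, and
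\begin{equation}\label{eq:hardy}
\Pi_-P_n^l,\quad \Pi_+P_n^r,\quad \Pi_+R_n^l,\quad \Pi_-R_n^r\quad\text{converge in }L^2(\Sigma).
\end{equation}

\noindent{\it Step 1: The limits vanish.} Since $e_{-\xi_n}R_n\wto0$, equation \eqref{eq:bulk} gives $(D_1+b)P=0$ away from $\Sigma$.

Let $\varphi$ be smooth and compactly supported in $\{\nu\cdot\tv>0\}$, and set $\varphi_n=e_{\xi_n}\tv^2\varphi$. On the support of $\varphi$, the phase $\xi_n\cdot z$ has first derivative at least $c|\xi_n|$ and second derivative $O(|\xi_n|)$. One integration by parts shows that each Fourier coefficient of $\varphi_n$ tends to zero, and that the coefficient of index $m<0$ is $O((|\xi_n|+|m|)^{-1})$. Hence $\varphi_n\wto0$ and $\Pi_-\varphi_n\to0$. By \eqref{eq:hardy},
\[
\int_\Sigma Q_n^l\bar\varphi=\int_\Sigma(\Pi_+R_n^l)\,\overline{\varphi_n}+\int_\Sigma R_n^l\,\overline{\Pi_-\varphi_n}\to0.
\]
Thus $Q_n^l\wto0$ on $\{\nu\cdot\tv>0\}$. Likewise, $Q_n^r\wto0$ on $\{\nu\cdot\tv<0\}$. Taking weak limits in \eqref{eq:elim} yields $P^r=GP^l$. By Proposition \ref{prop:RH}, $P=0$, and by symmetry $R=0$.

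\medskip
\noindent{\it Step 2: The traces converge in norm.} All four sequences in \eqref{eq:hardy} now tend to zero. Since $\Pi_\mp g\Pi_\pm$ is compact, for every continuous $g$ we have
\[
\int_\Sigma gP_n^l\overline{P_n^r}\to0,\qquad \int_\Sigma gQ_n^l\overline{Q_n^r}=\int_\Sigma gR_n^l\overline{R_n^r}\to0.
\]
Multiply the first line of \eqref{eq:elim} by the conjugate of the second, and integrate. The left-hand side and the cross terms tend to zero, which leaves
\[
\int_\Sigma\Gamma^l(\gamma_+^l+\gamma_-^r)|P_n^l|^2+\Gamma^r(\gamma_+^r+\gamma_-^l)|P_n^r|^2\to0.
\]
Both weights are bounded below by a positive constant, so $[P_n]\to0$ in $L^2(\Sigma)$. By symmetry, $[R_n]\to0$. Together with Step 1, this contradicts \eqref{eq:norm}. \qed

\section{Construction of a flat band}\label{sec:flat}

We use coordinates $z=e^{t+iy}$, with $y\in\R/2\pi\Z$. Until we return to the plane, $\nabla=(\partial_t,\partial_y)$, and the eigenvalue equation has the form $\nabla\cdot A\nabla u=-qu$ with $q=q(t)>0$. We construct the wave $u$ and its flux $F=A\nabla u$ first, and read off the medium afterwards.

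\subsection{From waves to media}

\begin{definition}
{\rm (Lossless pairs.)} A complex function $u$ and a $\C^2$-valued field $F$ form a lossless pair if
\[
\nabla\cdot F=-qu,\qquad \Im(\overline{\nabla u}\cdot F)=0.
\]
\end{definition}

\begin{proposition}\label{prop:alg}
{\rm (Recovering the medium.)} There is a smooth function $\mathcal A(e,g)$, defined for unit vectors $e\in\C^2$ and small $g\in\C^2$, with values in the Hermitian matrices, such that
\[
\mathcal A(e,0)=I,\qquad \det\Re\mathcal A(e,g)=1,\qquad \mathcal A(e,g)e=e+g\ \text{ if }e^*g\in\R.
\]
\end{proposition}

\begin{proof}
For real $s$, the matrix $I+ge^*+eg^*-\Re(e^*g)ee^*+s(I-ee^*)$ is Hermitian and has the last property. At $g=0$, $s=0$, the determinant of its real part equals $1$ and has $s$-derivative $\operatorname{tr}(I-ee^*)=1$. The implicit function theorem determines $s=s(e,g)$.
\end{proof}

\subsection{Transitions between evanescent waves}

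For $t\geq0$, take $q=e^{2t}$. For each integer $n\neq0$, a lossless pair is given by
\begin{equation}\label{eq:std}
u_n=e^{-|n|t+iny},\qquad F_n=\bigl(-|n|,\ i(n+q/n)\bigr)u_n.
\end{equation}

\begin{proposition}\label{prop:cell}
{\rm (Exact transition.)} There are constants $\delta_\star,C>0$ with the following property. Let $n,n'$ be integers of opposite sign, with $N=|n|<N'=|n'|$. Set
\[
\delta=\frac{N'-N}{N},\qquad L=\frac{1}{N'-N},
\]
and suppose that $\delta\leq\delta_\star$ and $[t_0,t_0+L]\subset[0,1]$. Then there is a smooth lossless pair $(u,F)$ on $t_0\leq t\leq t_0+L$ such that:
\begin{enumerate}
\item It equals $e^{Nt_0}(u_n,F_n)$ near $t=t_0$, and $\Theta e^{N'(t_0+L)}(u_{n'},F_{n'})$ near $t=t_0+L$, where $0<\Theta\leq e^{-1/\delta}$.
\item We have $|u|+|\nabla u|+|F|\leq CN$. Moreover, $\nabla u$ does not vanish, and
\begin{equation}\label{eq:est}
|\nabla^2u|\leq CN|\nabla u|,\qquad |F-\nabla u|+N^{-1}|\nabla(F-\nabla u)|\leq C\delta|\nabla u|.
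\end{equation}
\end{enumerate}
\end{proposition}

\noindent Proposition \ref{prop:cell} is proved in Appendix \ref{apx:cell}.

\subsection{Proof of Theorem \ref{thm:flat}}

It suffices to prove the theorem for small $\varepsilon$, with $C\varepsilon$ in place of $\varepsilon$ in the bounds on $a$.

\medskip
\noindent{\it Step 1: The outer ring.} Take an integer $N_0$ so large that $\varepsilon N_0\omega(1/N_0)\geq1$, and set
\[
N_{j+1}=N_j+\lfloor\varepsilon N_j\omega(1/N_j)\rfloor,\qquad \delta_j=\frac{N_{j+1}-N_j}{N_j},\qquad L_j=\frac{1}{\delta_jN_j}.
\]
Since $N\omega(1/N)$ increases with $N$, we have $\frac12\varepsilon\omega(1/N_j)\leq\delta_j\leq\varepsilon\omega(1/N_j)\leq2\varepsilon$. Consequently,
\[
L_j\leq\frac{2}{\delta_j^2}\Bigl(\frac1{N_j}-\frac1{N_{j+1}}\Bigr),\qquad
t_\infty:=\sum_jL_j\leq\frac{8}{\varepsilon^2}\int_0^{1/N_0}\frac{dr}{\omega(r)^2}.
\]
The integral converges, so $t_\infty\leq1$ for $N_0$ large.

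Apply Proposition \ref{prop:cell} on consecutive intervals of length $L_j$, starting at $t=0$, with the frequencies $(-1)^jN_j$. Multiply the $j$-th pair by $\Theta_0\cdots\Theta_{j-1}$. This gives a smooth lossless pair on $0\leq t<t_\infty$. Since $\Theta_jN_{j+1}/N_j\leq1/2$, the functions $u$, $\nabla u$ and $F$ tend uniformly to zero as $t\to t_\infty$. Extend them by zero. Then $u$ is $C^1$, $F$ is continuous, and $\nabla\cdot F=-qu$ holds weakly across $t=t_\infty$.

\medskip
\noindent{\it Step 2: The core.} Fix a nonzero $\varphi\in C_c^\infty((-3,-2))$ with $\varphi\geq0$, and a smooth $\kappa$ with $\kappa=1$ for $t\leq-1$ and $\kappa=0$ for $t\geq-1/2$. For $t\leq0$ and $M\geq0$, put $q=e^{2t}(1+M\varphi)$. Let $\phi$ solve
\[
\phi''=(N_0^2-\kappa q)\phi,\qquad \phi(t)=J_{N_0}(e^t)\ \text{ for }t\leq-3,
\]
where $J_{N_0}$ is the Bessel function. The Pr\"ufer angle of $\phi$ at $t=0$ is continuous in $M$, and it tends to infinity with $M$ by Sturm comparison. Choose $M$ so that $\phi'(0)=-N_0\phi(0)$, and rescale $\phi$ so that $\phi=e^{-N_0t}$ for $t\geq-1/2$. Set
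\[
u=\phi e^{iN_0y},\qquad F=\nabla u+\bigl(0,\ i(1-\kappa)qu/N_0\bigr).
\]
This pair is lossless and agrees with \eqref{eq:std} near $t=0$. It satisfies $F=\nabla u$ for $t\leq-1$. On $[-1,0]$, it satisfies $\nabla u\neq0$ and \eqref{eq:est} with $N=N_0$ and $\delta=N_0^{-2}\leq\delta_0$. As a function of $z$, $u$ is smooth at the origin.

\medskip
\noindent{\it Step 3: The medium.} Define
\[
A=\mathcal A\Bigl(\frac{\nabla u}{|\nabla u|},\frac{F-\nabla u}{|\nabla u|}\Bigr)\quad\text{for }-1\leq t<t_\infty,\qquad A=I\quad\text{otherwise}.
\]
By Proposition \ref{prop:alg}, $A\nabla u=F$ and $\det\Re A=1$ everywhere. Let $N(t)=N_j$ on the $j$-th interval, and $N(t)=N_0$ for $t<0$. Since $\mathcal A(e,0)=I$ for all $e$, the estimates \eqref{eq:est} give
\[
|A-I|\leq C\varepsilon\,\omega(1/N(t)),\qquad |\nabla A|\leq C\varepsilon N(t)\,\omega(1/N(t)).
\]
Consider a segment of length $r$. On the part where $N(t)\leq1/r$, we have $|\nabla A|\leq C\varepsilon\omega(r)/r$. On the remaining part, $|A-I|\leq C\varepsilon\omega(r)$. Each part is an interval, so $A$ has modulus of continuity $C\varepsilon\omega$.

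We now return to the plane. This conjugates $A$ by the rotation through the angle $y$, which preserves the above properties. We obtain
\[
-\nabla_x\cdot(S+a\sigma_2)\nabla_xu=(1+M\varphi)u,
\]
where $\det S=1$. The functions $S-I$ and $a$ are supported in $\{e^{-1}\leq|x|\leq e\}$ and have modulus of continuity $C\varepsilon\omega$.

\medskip
\noindent{\it Step 4: Normalization.} Let $f$ be the principal solution from Proposition \ref{prop:iso}. It is $C^{1,\alpha}$ for every $\alpha<1/2$, and the case $\alpha=1/4$ gives $\|Df-I\|_\infty\leq C\varepsilon$. The transformed coefficient is $I+(a\circ f^{-1})\sigma_2$, whose gyrotropy still has modulus of continuity $C\varepsilon\omega$. The transformed density is positive and lies in $C^\alpha$ for every $\alpha<1/2$.

The new wave and gyrotropy are supported in a disc whose radius does not depend on $\varepsilon$. Modify the density outside this disc so that it is constant outside the concentric disc of twice the radius. Dilate and translate the larger disc into the interior of a period cell, divide the resulting density by $E$, and extend the coefficients periodically. The translates of $u$ by $\Lambda$ are eigenfunctions with disjoint supports. \qed

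\section{Perspective and an open problem}\label{sec:open}

The identity \eqref{eq:mag} suggests that the gyrotropy needs a full derivative. Theorems \ref{thm:holder} and \ref{thm:flat} show that the threshold lies at half a derivative. Both proofs concern the coupling between the circular polarizations $\partial u$ and $\db u$. Above the threshold, this coupling becomes negligible for most large complex quasimomenta. Below it, the coupling can extinguish a wave within a finite distance.

The case $A\in C^{1/2}$ remains open. There the estimate \eqref{eq:high} below does not tend to zero. Our construction fails as well, because $\int_0\omega(r)^{-2}dr$ diverges for $\omega(r)=r^{1/2}$. It would also be of interest to extend Theorem \ref{thm:jump} to interfaces with corners, for which the compactness statement (C2) is not available.

\appendix

\section{Reduction to effective operators; Proof of Proposition \ref{prop:red}}\label{apx:red}

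\subsection{An averaged multiplier estimate}

\begin{proposition}\label{prop:avg}
For $1/2<\beta<1$ and large $\tau$,
\[
\Av_\tau\bigl(\|WbW^{-1}\|+\|W^{-1}bW\|\bigr)\leq C\|b\|_{C^\beta}.
\]
\end{proposition}

\begin{proof}
By taking adjoints, it suffices to treat $WbW^{-1}$. Let $\|b\|_{C^\beta}=1$. A smooth frequency cutoff gives $b=b^\flat+b^\sharp$, where $b^\flat$ has Fourier support in $\{|\eta|\leq\tau/8\}$, and
\[
\|b^\flat\|_{C^\beta}\leq C,\qquad \|b^\sharp\|_\infty\leq C\tau^{-\beta}.
\]
The symbol of $W^2$ is comparable to $\jb{\eta+\xi}/\jb{\eta}$. Hence
\begin{equation}\label{eq:W}
W(\eta)^2\leq C\bigl(1+\tau/\jb\eta\bigr),\qquad W(\eta)^{-2}\leq C\bigl(1+\tau/\jb{\eta+\xi}\bigr).
\end{equation}
Up to constants, the first inequality can be reversed on $\Omega_1=\{|\eta+\xi|\geq\tau/4\}$, and the second on $\Omega_2=\{|\eta|\geq\tau/4\}$.

\medskip
\noindent{\it Low frequencies.} By \eqref{eq:mult}, multiplication by $b^\flat$ is bounded, uniformly in $\tau$, in the norm
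\[
\|f\|_*^2=\sum_\eta\bigl(1+\tau/\jb\eta\bigr)|\hat f(\eta)|^2
\]
and in its dual norm. Split $f=f_1+f_2$, where $\hat f_1$ is the restriction of $\hat f$ to $\{|\eta+\xi|\geq\tau/2\}$. Then both $f_j$ and $b^\flat f_j$ have Fourier support in $\Omega_j$. For $g$ with Fourier support in $\Omega_1$, the norm $\|Wg\|$ is comparable to $\|g\|_*$. For $g$ with Fourier support in $\Omega_2$, it is comparable to the dual norm of $e_\xi g$. Thus $\|Wb^\flat f_j\|\leq C\|Wf_j\|$, and so $\|Wb^\flat W^{-1}\|\leq C$.

\medskip
\noindent{\it High frequencies.} Let $\lambda,\mu$ range over $1,2,4,\dots,\lambda_\star$, where $\lambda_\star$ is the largest power of two not exceeding $\tau$. Let $P_\lambda$ project onto the frequencies $\lambda\leq\jb\eta<2\lambda$ if $\lambda<\lambda_\star$, and onto $\jb\eta\geq\lambda_\star$ if $\lambda=\lambda_\star$. By \eqref{eq:W},
\[
\|Wb^\sharp W^{-1}\|\leq C\sum_{\lambda,\mu}\frac{\tau}{\sqrt{\lambda\mu}}\,\|P_\lambda b^\sharp P_\mu^\xi\|.
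\]
Each norm on the right is at most $C\tau^{-\beta}$. If $\lambda,\mu<\lambda_\star$, the Hilbert-Schmidt norm gives a second bound. The average is over at least $c\tau^2$ points, so by Parseval's identity,
\[
\Av_\tau\|P_\lambda b^\sharp P_\mu^\xi\|^2\leq\sum_{\jb\eta<2\lambda}\ \sum_{\jb{\eta'}<2\mu}\Av_\tau\bigl|\widehat{b^\sharp}(\eta-\eta'+\xi)\bigr|^2\leq C\,\frac{\lambda^2\mu^2}{\tau^2}\,\tau^{-2\beta}.
\]
In all cases,
\[
\Av_\tau\|P_\lambda b^\sharp P_\mu^\xi\|\leq C\tau^{-\beta}\min(1,\lambda\mu/\tau)\leq C\tau^{-\beta}\sqrt{\lambda\mu/\tau}.
\]
Summing over $\lambda$ and $\mu$,
\begin{equation}\label{eq:high}
\Av_\tau\|Wb^\sharp W^{-1}\|\leq C\tau^{1/2-\beta}(\log\tau)^2,
\end{equation}
which is bounded because $\beta>1/2$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:red}}

The operators $K_j$ and $\mathcal R_\xi$ depend linearly on the pair $(\gamma_+,\gamma_-)$. By \eqref{eq:mult} and Proposition \ref{prop:avg}, both $\|K_j\|$ and $\Av_\tau\|\mathcal R_\xi\|$ are bounded by a constant times its $C^\beta$ norm. By approximation with Fej\'er means, it suffices to treat the pairs $(e_\zeta,0)$ and $(0,e_\zeta)$, for $\zeta\in\Lambda^*$.

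Let $\mathsf u_j(\eta)$ be the symbol of $U_j$. For either pair, $T_je_\eta=m_j(\eta)e_{\eta+\zeta}$. For $(e_\zeta,0)$,
\[
m_1(\eta)=\mathsf u_1(\eta+\zeta)\,\frac{|\eta+\zeta+k_1|^{1/2}}{|\eta+k_1|^{1/2}},\qquad
m_2(\eta)=\mathsf u_2(\eta)\,\frac{|\eta+k_2|^{1/2}}{|\eta+\zeta+k_2|^{1/2}},
\]
and for $(0,e_\zeta)$ the indices $1$ and $2$ are interchanged. In both cases, \eqref{eq:T} gives the exact factorization
\[
T_\xi e_\eta=m_1(\eta)\,m_2(\eta+\xi)\,e_{\eta+\zeta}.
\]
The functions $\varkappa_j(\eta)=m_j(\eta)-\mathsf u_j(\eta+\zeta)$ tend to zero as $|\eta|\to\infty$. Since $K_je_\eta=\varkappa_j(\eta)e_{\eta+\zeta}$, the $K_j$ are compact. Finally, $\mathcal R_\xi e_\eta$ is $e_{\eta+\zeta}$ multiplied by
\[
\varkappa_1(\eta)\bigl(\mathsf u_2(\eta+\xi+\zeta)-\vartheta\bigr)+\varkappa_2(\eta+\xi)\bigl(\mathsf u_1(\eta+\zeta)+\bar\vartheta\bigr)+\varkappa_1(\eta)\varkappa_2(\eta+\xi).
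\]
In each term, the first factor is small unless its argument lies in a fixed bounded set, and on that set the second factor tends to zero as $|\xi|\to\infty$. Hence $\|\mathcal R_\xi\|\to0$. \qed

\section{The exact transition; Proof of Proposition \ref{prop:cell}}\label{apx:cell}

\subsection{Modes}

A {\it mode} is a triple $\mathsf a=(n,\phi,m)$, where $n$ is a nonzero integer and $\phi,m$ are real functions of $t$. It defines
\[
u=\phi e^{iny},\qquad F=\bigl(nm\phi,\ i((m\phi)'+q\phi/n)\bigr)e^{iny},
\]
and $\nabla\cdot F=-qu$ holds identically. The pair \eqref{eq:std} comes from the mode $(n,e^{-|n|t},-\sgn n)$. For a finite sum of modes, direct multiplication gives
\begin{equation}\label{eq:im}
\Im(\overline{\nabla u}\cdot F)=\sum_{\{\mathsf a,\tilde{\mathsf a}\}}B(\mathsf a,\tilde{\mathsf a})\sin\bigl((\tilde n-n)y\bigr).
\end{equation}
The sum is over unordered pairs of distinct modes, and $B$ is the antisymmetric expression
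\begin{equation}\label{eq:B}
B(\mathsf a,\tilde{\mathsf a})=(\tilde m-m)(\tilde n\phi'\tilde\phi+n\phi\tilde\phi')+\phi\tilde\phi\Bigl(n\tilde m'-\tilde nm'+q\Bigl(\frac n{\tilde n}-\frac{\tilde n}n\Bigr)\Bigr).
\end{equation}
In particular,
\begin{equation}\label{eq:same}
B(\mathsf a,\tilde{\mathsf a})=0\qquad\text{if }\tilde m=m\text{ and }m'=-q\Bigl(\frac1n+\frac1{\tilde n}\Bigr).
\end{equation}

\subsection{Definition of the pair}

By complex conjugation, we may assume $n>0$. Write $n_0=N$, $n_1=-N'$, and introduce the slow variable $s=(t-t_0)/L\in[0,1]$. We write $f=O_L(M)$ if $|f^{(p)}|\leq C_pML^{-p}$ for all $p\geq0$, with absolute constants $C_p$. Since $\delta\geq1/N$, we have
\[
1/L=\delta N\geq1,\qquad L/N\leq\delta.
\]
Fix smooth functions $\zeta,\chi_0,\chi_1$ of $s$, with values in $[0,1]$, such that:
\begin{itemize}
\item $\zeta=1$ on $[0.2,0.8]$, and $\zeta=0$ outside $[0.1,0.9]$;
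\item $\chi_1=0$ for $s\leq0.3$, and $\chi_1=1$ for $s\geq0.4$;
\item $\chi_0=1$ for $s\leq0.6$, and $\chi_0=0$ for $s\geq0.7$.
\end{itemize}
Primes continue to denote derivatives in $t$. For $j\in\{0,1\}$, write $k=1-j$, and define
\[
n_j^*=2n_k-n_j,\qquad m_j=-\sgn n_j-\zeta\Bigl(\frac1{n_j}+\frac1{n_j^*}\Bigr)\int_{t_0}^tq.
\]
All four frequencies are comparable to $N$ in absolute value, and $m_j=-\sgn n_j+O_L(L/N)$.

Set $\Phi_0=e^{-N(t-t_0)}$. By \eqref{eq:B}, for any function $\phi$,
\[
B\bigl((n_0,\Phi_0,m_0),(n_1,\phi,m_1)\bigr)=n_0(m_1-m_0)\Phi_0\bigl(\phi'+(N'+r)\phi\bigr),
\]
where $r=O_L(1/N)$ does not depend on $\phi$. Define
\[
\Phi_1=\exp\Bigl(-N'(t-t_0)-\int_{t_0}^t\zeta r\Bigr),\qquad \mathsf a_j=(n_j,\Phi_j,m_j).
\]
Then $B(\mathsf a_0,\mathsf a_1)=0$ for $s\in[0.2,0.8]$. Moreover, $\Phi_j'/\Phi_j=-|n_j|+O_L(1/N)$ and $(\Phi_1/\Phi_0)^{\pm1}=O_L(1)$.

Using \eqref{eq:B} again, we find functions $c_j,c_j^*$ such that, for any $\phi$,
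\begin{equation}\label{eq:c}
\begin{aligned}
B\bigl(\mathsf a_k,(n_j,\phi,m_j)\bigr)&=n_k(m_j-m_k)\Phi_k\,(\phi'+c_j\phi),\\
B\bigl(\mathsf a_k,(n_j^*,\phi,m_j)\bigr)&=n_k(m_j-m_k)\Phi_k\,(\phi'+c_j^*\phi).
\end{aligned}
\end{equation}
They satisfy $c_j^*-c_j=-2(N+N')+O_L(1/N)$. Also, $\Phi_j'+c_j\Phi_j=0$ for $s\in[0.2,0.8]$, since $B(\mathsf a_k,\mathsf a_j)=0$ there. We let $(u,F)$ be the sum of the four modes
\begin{equation}\label{eq:four}
(n_j,\ \chi_j\Phi_j+\psi_j,\ m_j),\qquad (n_j^*,\ \psi_j,\ m_j),\qquad\text{where}\quad \psi_j=\frac{\chi_j'\Phi_j}{c_j^*-c_j},\quad j=0,1.
\end{equation}

\subsection{Verification}

\noindent{\it The pair is lossless.} For $s\notin[0.3,0.7]$, only one mode is present, and \eqref{eq:im} vanishes. For $s\in[0.2,0.5]$ take $(j,k)=(1,0)$, and for $s\in[0.5,0.8]$ take $(j,k)=(0,1)$. The modes present are then $\mathsf a_k$ and the two modes \eqref{eq:four} with index $j$. The pair formed by the latter two contributes nothing to \eqref{eq:im}, by \eqref{eq:same}. By the choice of $\psi_j$,
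\[
(\chi_j\Phi_j+\psi_j)'+c_j(\chi_j\Phi_j+\psi_j)=\psi_j'+c_j^*\psi_j.
\]
By \eqref{eq:c}, the other two pairs therefore have equal coefficients $B$. Since $n_j^*-n_k=-(n_j-n_k)$, their contributions cancel.

\medskip
\noindent{\it Boundary values.} Near $s=0$ and $s=1$, we have $\zeta=0$, and the pair has the required form. Since $N'L=1+1/\delta$ and $\int|r|\leq C\delta$,
\[
\Theta=\exp\Bigl(-N'L-\int_{t_0}^{t_0+L}\zeta r\Bigr)\leq e^{-1/\delta}
\]
for $\delta_\star$ small.

\medskip
\noindent{\it Estimates.} We have $\psi_j=\Phi_0\,O_L(\delta)$ and $(\chi_j\Phi_j)'=-|n_j|\chi_j\Phi_j+\Phi_0\,O_L(\delta N)$. Hence each of $\nabla u$ and $F$ equals
\begin{equation}\label{eq:lead}
N\chi_0\Phi_0\,(-1,i)\,e^{iNy}+N'\chi_1\Phi_1\,(-1,-i)\,e^{-iN'y},
\end{equation}
plus at most four terms of the form $\Phi_0\,O_L(\delta N)e^{i\ell y}$ with $|\ell|\leq CN$. It follows that $|u|\leq C\Phi_0$, and
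\[
|\nabla u|+N^{-1}|\nabla^2u|\leq CN\Phi_0,\qquad |F-\nabla u|+N^{-1}|\nabla(F-\nabla u)|\leq C\delta N\Phi_0.
\]
The circular polarizations $(-1,i)$ and $(-1,-i)$ are orthogonal in $\C^2$, so the two terms of \eqref{eq:lead} cannot cancel. Since $\max(\chi_0,\chi_1)=1$, we obtain $|\nabla u|\geq cN\Phi_0$ for $\delta_\star$ small. This proves \eqref{eq:est} and, as $\Phi_0\leq1$, the remaining bound. \qed

\begin{thebibliography}{99}

\bibitem{Al} G. Alessandrini. Strong unique continuation for general elliptic equations in 2D. {\it J. Math. Anal. Appl.} 386 (2012), 669--676.

\bibitem{AIM} K. Astala, T. Iwaniec and G. Martin. {\it Elliptic Partial Differential Equations and Quasiconformal Mappings in the Plane}. Princeton University Press, 2009.

\bibitem{BCD} H. Bahouri, J.-Y. Chemin and R. Danchin. {\it Fourier Analysis and Nonlinear Partial Differential Equations}. Springer, 2011.

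\bibitem{BS} M. Sh. Birman and T. A. Suslina. A periodic magnetic Hamiltonian with a variable metric. The problem of absolute continuity. {\it St. Petersburg Math. J.} 11 (2000), 203--232.

\bibitem{HC} Boundary measurements and unique continuation for scalar H\"older conductivities. Preprint, arXiv:2612.10207.

\bibitem{BU} R. M. Brown and G. Uhlmann. Uniqueness in the inverse conductivity problem for nonsmooth conductivities in two dimensions. {\it Comm. Partial Differential Equations} 22 (1997), 1009--1027.

\bibitem{CMW} J. Chaban, J. L. Marzuola and M. I. Weinstein. Edge states in square lattice media and their deformations. Preprint, arXiv:2508.09352.

\bibitem{Da} L. I. Danilov. Absence of eigenvalues for the generalized two-dimensional periodic Dirac operator. arXiv:math-ph/0703029.

\bibitem{Fi} N. Filonov. Second-order elliptic equation of divergence form having a compactly supported solution. {\it J. Math. Sci.} 106 (2001), 3078--3086.

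\bibitem{FS} N. Filonov and A. V. Sobolev. Absence of the singular continuous component in spectra of analytic direct integrals. {\it J. Math. Sci.} 136 (2006), 3826--3831.

\bibitem{FH} X. Fu and Z. Huang. Absence of flat bands for generic periodic tensors. Preprint, arXiv:2612.10563.

\bibitem{GK} I. Gohberg and N. Krupnik. {\it One-Dimensional Linear Singular Integral Equations, I}. Birkh\"auser, 1992.

\bibitem{HT} B. Haberman and D. Tataru. Uniqueness in Calder\'on's problem with Lipschitz conductivities. {\it Duke Math. J.} 162 (2013), 497--516.

\bibitem{HR} F. D. M. Haldane and S. Raghu. Possible realization of directional optical waveguides in photonic crystals with broken time-reversal symmetry. {\it Phys. Rev. Lett.} 100 (2008), 013904.

\bibitem{Je} C. Jeznach. Elliptic unique continuation below the Lipschitz threshold. Preprint, arXiv:2507.23614.

\bibitem{Ku01} P. Kuchment. The mathematics of photonic crystals. In {\it Mathematical Modeling in Optical Science}, SIAM, 2001, 207--272.

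\bibitem{Ku16} P. Kuchment. An overview of periodic elliptic operators. {\it Bull. Amer. Math. Soc.} 53 (2016), 343--414.

\bibitem{Mi} K. Miller. Nonunique continuation for uniformly parabolic and elliptic equations in self-adjoint divergence form with H\"older continuous coefficients. {\it Arch. Rational Mech. Anal.} 54 (1974), 105--117.

\bibitem{Mo} A. Morame. Absence of singular spectrum for a perturbation of a two-dimensional Laplace-Beltrami operator with periodic electromagnetic potential. {\it J. Phys. A} 31 (1998), 7593--7601.

\bibitem{Pl} A. Pli\'s. On non-uniqueness in Cauchy problem for an elliptic second order differential equation. {\it Bull. Acad. Polon. Sci.} 11 (1963), 95--100.

\bibitem{Ro} J.-P. Rosay. Uniqueness in rough almost complex structures, and differential inequalities. {\it Ann. Inst. Fourier} 60 (2010), 2261--2273.

\bibitem{SS} E. Shargorodsky and A. V. Sobolev. Quasiconformal mappings and periodic spectral problems in dimension two. {\it J. Anal. Math.} 91 (2003), 67--103.

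\bibitem{So} A. V. Sobolev. Absolute continuity of the periodic magnetic Schr\"odinger operator. {\it Invent. Math.} 137 (1999), 85--112.

\bibitem{Th} L. E. Thomas. Time dependent approach to scattering from impurities in a crystal. {\it Comm. Math. Phys.} 33 (1973), 335--343.

\bibitem{Wa} Z. Wang, Y. Chong, J. D. Joannopoulos and M. Solja\v{c}i\'c. Observation of unidirectional backscattering-immune topological electromagnetic states. {\it Nature} 461 (2009), 772--775.

\end{thebibliography}

\end{document}
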